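\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{The nonlinear Schr\"odinger equation\\
on an arbitrary open set of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On $\R^2$ and on smooth planar domains, the defocusing nonlinear Schr\"odinger
equation is globally well posed in the energy space for every power. On an
arbitrary open set this has been known only up to the cubic power. We remove
that restriction, and we allow every nonlinearity below the Trudinger growth.
The main step is an $L^\infty$ estimate, exponentially square integrable in
time, for the unitary groups generated by powers of the Dirichlet Laplacian.
Its constants do not depend on the open set.
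\end{abstract}

\section{Introduction}

Throughout, $\Omega$ is a nonempty open subset of $\R^2$. It may be unbounded
or disconnected, and nothing is assumed about its boundary. We write
$A=-\Delta$ for the self-adjoint operator on $L^2(\Omega)$ with form domain
$H^1_0(\Omega)$, and we study the problem
\begin{equation}\label{nls}
i\partial_t u=Au+f(u),\qquad u(0)=u_0\in H^1_0(\Omega).
\end{equation}
The model case is $f(u)=\pm|u|^{p-1}u$ with $1<p<\infty$.

Weak solutions exist locally in time for every $p$ by compactness
\cite[Chapter~3]{Caz}. The difficulties are uniqueness and the persistence of
regularity. For $p=3$, Brezis and Gallou\"et \cite{BG} obtained global $H^2$
solutions from their logarithmic inequality. Vladimirov \cite{Vl}, Ogawa
\cite{Og} and Ogawa--Ozawa \cite{OO} proved uniqueness for $p\le3$; see also
\cite{Ha}. These arguments end with an inequality of Osgood type, which gives
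nothing for $p>3$. Ozawa and Visciglia \cite{OV} reached $p=4$ for $H^2$ data by
a modified energy. Higher powers have been treated by Strichartz estimates that
lose less than one derivative, following Burq--G\'erard--Tzvetkov \cite{BGT}.
Such estimates hold on smooth domains \cite{An,BSS} and on polygons \cite{BFHM},
but they fail on general open sets (see Appendix~A). As far as we know,
uniqueness in $H^1_0(\Omega)$ for $p>3$ and global regularity for $p>4$ have
remained open on general open sets.

Our starting point is the method of Iwabuchi \cite{Iw}, which builds on
\cite{IMT,JN}. There a function of $A$ is cut into dyadic pieces, and the piece
of frequency $1/r$ is split into two factors. One is a power of the rescaled
resolvent, controlled by the Gaussian bound for the heat kernel. The other is
estimated in $L^2$ on cubes, and the results are summed over the cubes. This
gives estimates for $e^{-tA^{\alpha/2}}$ in the Besov spaces $B^s_{p,q}(A)$ with
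no information on $\partial\Omega$. In dimension two the first factor yields
$B^1_{2,1}(A)\subset L^\infty(\Omega)$, whereas the energy space is the larger
space $B^1_{2,2}(A)$. We shall refine both factors so as to close this gap along
the unitary group, and then solve \eqref{nls} for all powers.

We first fix the class of nonlinearities and the notion of solution.

\medskip\noindent
{\bf Definition.} {\it
{\rm (i)} A map $f:\mathbb C\to\mathbb C$ is admissible if it is $C^1$ in the
real sense, $f(\R)\subset\R$, $f(e^{i\theta}z)=e^{i\theta}f(z)$ for
$\theta\in\R$, and
\begin{equation}\label{growth}
|f'(z)|\le C_\varepsilon e^{\varepsilon|z|^2}\quad\text{for every }\varepsilon>0 .
\end{equation}
We put $W(z):=\int_0^{|z|}f(s)\,ds$ and
$\mathcal E(u):=\frac12\|\nabla u\|_{L^2}^2+\int_\Omega W(u)\,dx$.

\noindent{\rm (ii)} A weak solution on a compact interval $I$ is a function
$u\in L^\infty(I;H^1_0(\Omega))\cap W^{1,\infty}(I;H^{-1}(\Omega))$ that
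satisfies $i\partial_tu=Au+f(u)$ in $H^{-1}(\Omega)$ for a.e.\ $t\in I$.}

\medskip
Every power $\pm|z|^{p-1}z$ is admissible, and so is $(e^{|z|}-1)z$. A weak
solution is identified with its representative in $C(I;L^2(\Omega))$.

We state three theorems: a linear estimate, uniqueness, and well-posedness.
On $\R^2$, the Strichartz and Sobolev inequalities show that
$e^{it\Delta}u_0\in L^m(0,1;L^\infty)$ for $u_0\in H^1(\R^2)$ and all
$m<\infty$. This remains true on every open set, in a stronger form.

\begin{thm}\label{thm:lin}
Let $I$ be a compact interval with $|I|\le1$.

\noindent{\rm (i)} For each $\alpha>0$ there are $c,C>0$, depending only on
$\alpha$, such that
\begin{equation}\label{lin1}
\int_I\exp\Big(c\,\frac{\|e^{-itA^{\alpha/2}}u_0\|_{L^\infty}^2}
{\|u_0\|_{H^1}^2}\Big)\,dt\le C
\quad\text{for all }u_0\in H^1_0(\Omega)\setminus\{0\}.
\end{equation}
{\rm (ii)} There are absolute constants $c,C>0$ such that, if $M>0$ and
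$u:I\to H^1_0(\Omega)$ satisfies
\[
\|u(t)\|_{H^1}\le M,\qquad \|u(t)-e^{-i(t-s)A}u(s)\|_{L^2}\le M|t-s|
\quad\text{for all }s,t\in I,
\]
then
\begin{equation}\label{lin2}
\int_I\exp\big(cM^{-2}\|u(t)\|_{L^\infty}^2\big)\,dt\le C .
\end{equation}
\end{thm}

\noindent{\bf Remark.} For $\alpha=2$, Appendix~A shows that neither the square
in the exponent nor the space $H^1_0(\Omega)$ can be improved.

\medskip
On $\R^2$, uniqueness for a power nonlinearity holds among all weak solutions,
with no auxiliary condition \cite[Chapter~4]{Caz}. The same is true on $\Omega$.

\begin{thm}\label{thm:uni}
Let $f$ be admissible and $M>0$. There is $C=C(f,M)$ such that any two weak
solutions $u,v$ on $I$, both bounded by $M$ in $H^1_0(\Omega)$, satisfy
\begin{equation}\label{stab}
\|u(t)-v(t)\|_{L^2}\le e^{C(1+|t-s|)}\|u(s)-v(s)\|_{L^2}
\quad\text{for all }s,t\in I .
\end{equation}
In particular, \eqref{nls} has at most one weak solution.
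\end{thm}

The last theorem carries the subcritical theory on $\R^2$ over to $\Omega$.

\begin{thm}\label{thm:wp}
Let $f$ be admissible.

\noindent{\rm (i)} For each $M>0$ there is $T=T(f,M)>0$ such that, if
$\|u_0\|_{H^1}\le M$, then \eqref{nls} has a solution
$u\in C([-T,T];H^1_0(\Omega))$.

\noindent{\rm (ii)} If $u$ is a weak solution on $I\ni0$ and
$u_0\in\mathcal D(A)$, then $u\in C(I;\mathcal D(A))\cap C^1(I;L^2(\Omega))$.

\noindent{\rm (iii)} Every weak solution conserves $\|u(t)\|_{L^2}$ and
$\mathcal E(u(t))$. The map $u_0\mapsto u$ in {\rm (i)} is continuous into
$C([-T,T];H^1_0(\Omega))$.

\noindent{\rm (iv)} If $W\ge0$, and in particular if $f(u)=|u|^{p-1}u$ with
$1<p<\infty$, then the solution is global and bounded in $H^1_0(\Omega)$. If
moreover $u_0\in\mathcal D(A)$, then $\|Au(t)\|_{L^2}\le Ce^{C|t|}$ with $C$
depending on $f$ and $u_0$.
\end{thm}

The proof of Theorem~\ref{thm:lin} rests on an alternative. Consider a point
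$x$ and a frequency $1/r$. If $\R^2\setminus\Omega$ has small capacity in a disc
of radius about $\rho r$ around $x$, then waves of that frequency disperse near
$x$, and we gain a power of $\rho$ (Lemma~\ref{lem:disp}). If it does not, then
the mass of the resolvent kernel at $x$ drops between the scales $r$ and
$\rho^2r$. That mass multiplies the corresponding dyadic piece at $x$, so only
$O(\log\rho)$ frequencies of the second kind effectively contribute
(Lemma~\ref{lem:count}). The logarithm is special to the plane, and it is beaten
by the power. We do not address uniqueness in dimensions $d\ge3$.

Several ingredients are adapted from earlier work. The passage from spectral
clusters to space-time estimates is as in \cite{MSS,BLP}, and the use of time
intervals depending on the frequency is as in \cite{BGT}. Lemma~\ref{lem:res}
follows the idea of Kato's smooth perturbations \cite{Ka}, and
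Lemma~\ref{lem:count} is a relative of Maz'ya's quantitative form of the Wiener
test \cite{Ma}.

Section~2 contains the two lemmas just described. The three theorems are proved
in Sections~3--5, and Appendix~A discusses optimality.

We end with some notation. Functions on an open set are extended by zero to
$\R^2$, and a function of its Dirichlet Laplacian acts on $L^2(\R^2)$ by
restriction and extension. We write $\|\cdot\|_{a\to b}$ for the operator norm
from $L^a$ to $L^b$, and $\|u\|_{H^1}=\|(1+A)^{1/2}u\|_{L^2}$. From now on
\[
q:=10,\qquad q':=10/9 .
\]
No constant $c$ or $C$ in Sections~2 and~3 depends on $\Omega$.

\section{Preliminary}

For $r>0$ put $S_r:=(1+r^2A)^{-1}$. The Dirichlet heat kernel is nonnegative
and increases with the open set. Hence so does the kernel of $S_r$, and
\begin{equation}\label{ker}
0\le S_r(x,y)\le r^{-2}G(|x-y|/r),\qquad
G(s):=\frac1{2\pi}\int_1^\infty\frac{e^{-s\tau}}{\sqrt{\tau^2-1}}\,d\tau .
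\end{equation}
The upper bound is the kernel of $(1-r^2\Delta)^{-1}$ on $\R^2$, and its
integral in $y$ is $1$. The function $2\pi G$ is the Bessel function $K_0$. It
has a logarithmic singularity at $0$, it is $O(e^{-s})$ at infinity, and
\begin{equation}\label{Gder}
0\le-sG'(s)\le\frac1{2\pi}.
\end{equation}
The mass of the resolvent kernel is
\[
h_r(x):=\int_\Omega S_r(x,y)\,dy\in[0,1].
\]

For a compact set $E\subset\R^2$, let $A_E$ be the Dirichlet Laplacian on
$\R^2\setminus E$, and put
\[
k_r^E:=1-(1+r^2A_E)^{-1}1,\qquad \capa_r(E):=r^{-2}\int_{\R^2}k_r^E\,dx .
\]
Thus $0\le k_r^E\le1$, $\capa_r(E)$ increases with $E$, and
$\capa_r(E)=\capa_1(r^{-1}E)$. The function $k_r^E$ is the equilibrium potential
of $E$ for $r^{-2}-\Delta$. We use two classical facts about it
\cite[Chapters~2 and~4]{FOT}, in which
$U_r\nu(x):=\int G(|x-y|/r)\,d\nu(y)$.
\begin{itemize}
\item[(P1)] There is a positive measure $\mu$ on $E$ with
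$\mu(E)=\capa_r(E)<\infty$, $U_r\mu=k_r^E$ a.e., and $U_r\mu\le1$ everywhere.
\item[(P2)] If $\nu$ is a finite positive measure on $E$ and $U_r\nu\le1$
everywhere, then $U_r\nu\le k_r^E$ a.e.
\end{itemize}

\noindent{\bf Definition.} {\it Let $\delta\in(0,1)$ be the absolute constant
of Lemma~{\rm\ref{lem:res}} below. For $r>0$ and $\rho\ge1$ we set}
\begin{gather*}
Y(r,\rho):=\big\{x\in\R^2\ \big|\
\capa_r\big(\overline B(x,4\rho r)\setminus\Omega\big)\le\delta\big\},\\
Y^*(r,\rho):=\bigcup_{x\in Y(r,\rho)}B(x,\rho r).
\end{gather*}

The set $Y(r,\rho)$ shrinks as $\rho$ grows, and $Y^*(r,\rho)$ is open. The
next two lemmas are the two sides of the alternative.

\begin{lem}\label{lem:disp}
Let $\alpha>0$, $r>0$ and $\rho\ge1$, and let $J$ be an interval of length
$\rho r^\alpha$. If $g\in L^2(\Omega)$ has spectral support in $[1/(2r),2/r]$
with respect to $\sqrt A$, then
\begin{equation}\label{disp}
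\frac1{|J|}\int_J r^{-2}\big\|e^{-itA^{\alpha/2}}g\big\|_{L^q(Y^*(r,\rho))}^q\,dt
\le C\rho^{-1}\big(r^{-1}\|g\|_{L^2}\big)^q ,
\end{equation}
where $C$ depends only on $\alpha$.
\end{lem}

\begin{lem}\label{lem:count}
There is an absolute constant $C$ such that, for all $x\in\Omega$ and all
integers $n\ge3$,
\begin{equation}\label{count}
\sum_{j\in\mathbb Z,\ x\notin Y(2^{-j},2^n)}h_{2^{-j}}(x)^{1/2}\le Cn .
\end{equation}
\end{lem}

Lemma~\ref{lem:disp} will be deduced from a resolvent estimate outside an
obstacle of small capacity. The diameter of the obstacle plays no role in it.

\begin{lem}\label{lem:res}
There are absolute constants $\delta\in(0,1)$ and $C>0$ such that, if $E$ is
compact and $\capa_1(E)\le\delta$, then
\[
\|(A_E-z)^{-1}\|_{q'\to q}\le C
\quad\text{for }\tfrac14\le\operatorname{Re}z\le4,\quad
0<|\operatorname{Im}z|\le1 .
\]
\end{lem}

\noindent{\bf Proof.} The free resolvent $(-\Delta-z)^{-1}$ is convolution with
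a Hankel function, which is bounded by $C(1+\log_+|x|^{-1})(1+|x|)^{-1/2}$
uniformly in these $z$. This majorant is in $L^5(\R^2)$, so Young's inequality
gives
\begin{equation}\label{free}
\|(-\Delta-z)^{-1}\|_{q'\to q}\le C .
\end{equation}

Put $D:=(1-\Delta)^{-1}-(1+A_E)^{-1}$. Its kernel lies between $0$ and
$G(|x-y|)$, so $\|D\|_{2\to2}$, $\|D\|_{2\to q}$, $\|D\|_{q'\to q'}$ and
$\|D\|_{q'\to q}$ are bounded by an absolute constant. Also $D1=k_1^E$ takes
values in $[0,1]$ and has integral at most $\delta$. Hence
$\|D\|_{\infty\to1}\le\delta$ and $\|D\|_{\infty\to q}\le\delta^{1/10}$.
Interpolating these with the two bounds on $L^2$, we get
\begin{equation}\label{Dsmall}
\|D\|_{q\to q'}\le C\delta^{4/5},\qquad \|D\|_{q\to q}\le C\delta^{2/25}.
\end{equation}

Let $g\in L^2\cap L^{q'}$ vanish on $E$, and put $v:=(A_E-z)^{-1}g$. Then
$v\in H^1(\R^2)\subset L^q$. With $g_1:=g+(1+z)v$ we have $v=(1+A_E)^{-1}g_1$,
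and so $w:=(1-\Delta)^{-1}g_1$ equals $v+Dg_1$. It follows that
$(-\Delta-z)w=g-(1+z)Dg_1$, that is,
\[
v=(-\Delta-z)^{-1}\big(g-(1+z)Dg_1\big)-Dg_1 .
\]
By \eqref{free}, \eqref{Dsmall} and the bounds for $D$ on $L^{q'}$,
\[
\|v\|_{L^q}\le C\|g\|_{L^{q'}}+C\delta^{2/25}\|v\|_{L^q}.
\]
We fix $\delta$ so small that the last term can be absorbed.
\hfill$\Box$

\medskip\noindent
{\bf Proof of Lemma \ref{lem:disp}.} By dilation and translation in time we
may assume that $r=1$ and $J=[0,\rho]$. Write $Y=Y(1,\rho)$ and
$Y^*=Y^*(1,\rho)$. Fix an even Schwartz function $\chi\ge0$ such that
$\chi\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat\chi\subset[-1,1]$, where
$\widehat\chi(\sigma)=\int e^{-it\sigma}\chi(t)\,dt$.

We first prove the spectral cluster estimate
\begin{equation}\label{cluster}
\big\|1_{Y^*}1_{[\lambda-1/\rho,\lambda+1/\rho]}(\sqrt A)\big\|_{2\to q}
\le C\rho^{-1/2}\quad\text{for }\tfrac12\le\lambda\le2 .
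\end{equation}
Put $F(s):=\chi(\rho(s-\lambda))+\chi(\rho(s+\lambda))$. Since $F\ge1$ on the
interval in \eqref{cluster}, it is enough to estimate $1_{Y^*}F(\sqrt A)$.

Let $E$ be compact with $\capa_1(E)\le\delta$, and put $z:=\lambda^2+i/\rho$
and $T:=(A_E-z)^{-1}$. Then $TT^*=\frac\rho{2i}(T-T^*)$, so Lemma~\ref{lem:res}
gives $\|T\|_{2\to q}\le C\rho^{1/2}$. For $s\ge0$ we have
$|s^2-z|\le C\rho^{-1}(1+\rho|s-\lambda|)^2$, and therefore
$F(s)|s^2-z|\le C\rho^{-1}$. Thus
\begin{equation}\label{FE}
\|F(\sqrt{A_E})\|_{2\to q}\le C\rho^{-1/2}.
\end{equation}

Take a maximal $\rho$-separated set $\{x_i\}\subset Y$, and put
\[
B_i:=B(x_i,2\rho),\qquad B_i':=\overline B(x_i,3\rho),\qquad
E_i:=\overline B(x_i,4\rho)\setminus\Omega .
\]
The $B_i$ cover $Y^*$, the $B_i'$ have bounded overlap, and
$\capa_1(E_i)\le\delta$. The Dirichlet wave equation has propagation speed at
most one on every open set (see, e.g., \cite{Si}). So for
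$\varphi\in C_0^\infty(\Omega\cap B_i)$ and $|t|\le\rho$, the wave
$\cos(t\sqrt A)\varphi$ is supported in $B_i'$. The open sets $\Omega$ and
$\R^2\setminus E_i$ coincide in $B(x_i,4\rho)$. Hence this wave is also a finite
energy solution of the Dirichlet problem on $\R^2\setminus E_i$, and it equals
$\cos(t\sqrt{A_{E_i}})\varphi$. As $F$ is even and $\widehat F$ is supported in
$[-\rho,\rho]$, we obtain
$F(\sqrt A)1_{B_i}=1_{B_i'}F(\sqrt{A_{E_i}})1_{B_i}$. Taking adjoints, using
\eqref{FE} and summing over the discs, we find for $w\in L^2$ that
\[
\|F(\sqrt A)w\|_{L^q(Y^*)}^q\le C\rho^{-q/2}\sum_i\|w\|_{L^2(B_i')}^q
\le C\rho^{-q/2}\|w\|_{L^2}^q .
\]
This proves \eqref{cluster}.

We now pass to the evolution. By the spectral theorem,
\[
\chi(t/\rho)e^{-itA^{\alpha/2}}g=\frac1{2\pi}\int_\R e^{-it\tau}g_\tau\,d\tau,
\qquad g_\tau:=\rho\,\widehat\chi\big(\rho(A^{\alpha/2}-\tau)\big)g,
\]
and $\int\|g_\tau\|_{L^2}^2\,d\tau=C\rho\|g\|_{L^2}^2$. We have $g_\tau=0$ unless
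$|\tau|\le2^\alpha+1$. The spectral support of $g_\tau$ lies in
$\{s\in[\frac12,2]\mid|s^\alpha-\tau|\le1/\rho\}$, an interval of length at most
$C/\rho$. So \eqref{cluster} gives
$\|g_\tau\|_{L^q(Y^*)}\le C\rho^{-1/2}\|g_\tau\|_{L^2}$. We apply the
Hausdorff--Young inequality in $t$, then Minkowski's inequality (as $q'\le q$),
and then H\"older's inequality in $\tau$:
\[
\big\|e^{-itA^{\alpha/2}}g\big\|_{L^q([0,\rho]\times Y^*)}
\le C\Big(\int\|g_\tau\|_{L^q(Y^*)}^{q'}\,d\tau\Big)^{1/q'}
\le C\|g\|_{L^2}.
\]
This is \eqref{disp}.
\hfill$\Box$

\medskip\noindent
{\bf Proof of Lemma \ref{lem:count}.} For $r<R$, the resolvent identity reads
$S_R=\frac{r^2}{R^2}S_r+(1-\frac{r^2}{R^2})S_rS_R$. Integrating the kernels gives
\begin{equation}\label{mass}
h_r(x)-h_R(x)=\Big(1-\frac{r^2}{R^2}\Big)\int_\Omega S_r(x,y)\,(1-h_R(y))\,dy .
\end{equation}
In particular $h_r(x)$ is nonincreasing in $r$.

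Suppose that $\rho\ge8$ and $x\notin Y(r,\rho)$. Put $R:=\rho^2r$ and
$E:=\overline B(x,4\rho r)\setminus\Omega$. Let $\mu$ be the measure in (P1) at
the scale $r$, so that $m:=\mu(E)>\delta$. By \eqref{Gder},
\[
U_R\mu\le U_r\mu+\frac m{2\pi}\log\frac Rr\le1+\frac m\pi\log\rho .
\]
For a lower bound, put $\sigma(y):=|x-y|/(\rho r)$. If $w\in E$, then
$|y-w|/R\le(4+\sigma(y))/\rho$. The formula for $G$ in \eqref{ker} gives
\[
2\pi G(s)\ge\int_1^\rho e^{-s\tau}\frac{d\tau}\tau\ge e^{-s\rho}\log\rho ,
\]
and hence $U_R\mu(y)\ge\frac m{2\pi}e^{-4-\sigma(y)}\log\rho$. Since
$\Omega\subset\R^2\setminus E$, we have $1-h_R\ge k_R^E$. So (P2) at the scale
$R$ yields
\begin{equation}\label{kill}
1-h_R(y)\ge\frac{m\log\rho}{2\pi+2m\log\rho}\,e^{-4-\sigma(y)}
\ge c\,e^{-\sigma(y)}\quad\text{for a.e. }y .
\end{equation}

As $4\sigma(y)\le|x-y|/(2r)$, the bound \eqref{ker} shows that
$\int S_r(x,y)e^{4\sigma(y)}dy\le C$. By H\"older's inequality,
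\[
h_r(x)\le C\Big(\int_\Omega S_r(x,y)e^{-\sigma(y)}\,dy\Big)^{4/5}.
\]
Together with \eqref{mass} and \eqref{kill}, this gives
$h_r(x)-h_R(x)\ge c\,h_r(x)^{5/4}$. By the concavity of $s\mapsto s^{1/4}$,
\[
h_r(x)^{1/2}\le C\big(h_r(x)^{1/4}-h_R(x)^{1/4}\big).
\]

Now take $r=2^{-j}$ and $\rho=2^n$. The sequence $H_j:=h_{2^{-j}}(x)^{1/4}$ is
nondecreasing with values in $[0,1]$. The sum in \eqref{count} is therefore at
most $C\sum_{j\in\mathbb Z}(H_j-H_{j-2n})\le2Cn$.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:lin}}

Fix a nonnegative $\phi_0\in C_0^\infty(\R)$ supported in $[\frac12,2]$ such that
the functions $\phi_j:=\phi_0(2^{-j}\cdot)$, $j\in\mathbb Z$, add up to $1$ on
$(0,\infty)$. We prove both parts at once. Let $\alpha>0$, and let
$u\in C([0,2];L^2(\Omega))$ take values in $H^1_0(\Omega)$ and satisfy
\begin{gather}
\|u(t)\|_{H^1}\le1,\label{hyp1}\\
\big\|\phi_j(\sqrt A)\big(u(t)-e^{-i(t-s)A^{\alpha/2}}u(s)\big)\big\|_{L^2}
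\le2^{(\frac\alpha2-1)j}|t-s|\label{hyp2}
\end{gather}
for all $s,t\in[0,2]$ and $j\ge1$. We shall show that
\begin{equation}\label{tail}
\big|\{t\in[0,1]\mid\|u(t)\|_{L^\infty}>C_1\sqrt N\}\big|\le C2^{-N/2}
\quad\text{for all integers }N\ge3,
\end{equation}
with constants that depend only on $\alpha$.

\medskip\noindent
{\bf Proof of \eqref{tail}.} For $j\ge1$ and $n\ge3$, put
\begin{gather*}
u_j:=\phi_j(\sqrt A)u,\qquad v_j:=(1+4^{-j}A)u_j,\qquad
a_j(t):=2^j\|v_j(t)\|_{L^2},\\
b_{j,n}(t):=2^{2j/q}\|v_j(t)\|_{L^q(Y^*(2^{-j},2^n))},\qquad
\beta_n(t):=\Big(\sum_{j\ge4n/\alpha}b_{j,n}(t)^q\Big)^{1/q}.
\end{gather*}
Thus $u_j=S_{2^{-j}}v_j$. By \eqref{hyp1} and the spectral theorem,
\begin{equation}\label{asum}
\sum_{j\ge1}a_j(t)^2\le C .
\end{equation}
The remainder $u_{\rm low}:=u-\sum_{j\ge1}u_j$ has spectral support in $[0,2]$.
Hence $\|u_{\rm low}\|_{L^\infty}\le
\|S_1\|_{2\to\infty}\|(1+A)u_{\rm low}\|_{L^2}\le C$.

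\medskip\noindent
{\it Step 1. Bounds for a single piece.} Let $r=2^{-j}$ and $x\in\Omega$. The
function $S_r(x,\cdot)$ has $L^1$ norm $h_r(x)$. By \eqref{ker}, its $L^2$ norm
is at most $Cr^{-1}$ and its $L^4$ norm is at most $Cr^{-3/2}$. Its $L^4$ norm
outside $B(x,\rho r)$ is at most $Ce^{-\rho/2}r^{-3/2}$. H\"older's inequality
then gives
\begin{gather*}
\|S_r(x,\cdot)\|_{L^2}\le Ch_r(x)^{1/3}r^{-1},\qquad
\|S_r(x,\cdot)\|_{L^{q'}}\le Ch_r(x)^{4/5}r^{-2/q},\\
\|S_r(x,\cdot)\|_{L^2(\R^2\setminus B(x,\rho r))}
\le Ce^{-\rho/3}h_r(x)^{1/3}r^{-1}.
\end{gather*}
From $u_j(t,x)=\int S_r(x,y)v_j(t,y)\,dy$ we obtain
\begin{equation}\label{pt1}
|u_j(t,x)|\le Ch_{2^{-j}}(x)^{1/3}a_j(t).
\end{equation}
If $x\in Y(2^{-j},2^n)$, then $B(x,2^{n-j})\subset Y^*(2^{-j},2^n)$. Splitting
the integral into this disc and its complement, we get
\begin{equation}\label{pt2}
|u_j(t,x)|\le Ch_{2^{-j}}(x)^{4/5}b_{j,n}(t)
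+Ce^{-2^n/3}h_{2^{-j}}(x)^{1/3}a_j(t).
\end{equation}

\noindent
{\it Step 2. Summation over the frequencies.} For $x\in\Omega$ and $n\ge3$, put
\[
\mathcal B_n:=\{j\ge1\mid x\notin Y(2^{-j},2^n)\ \text{ or }\ j<4n/\alpha\}.
\]
These sets increase with $n$ and exhaust the positive integers. Since
$h_r\le1$, Lemma~\ref{lem:count} shows that
\begin{equation}\label{Bsum}
\sum_{j\in\mathcal B_n}h_{2^{-j}}(x)^\theta\le Cn
\quad\text{for all }\theta\ge\tfrac12 .
\end{equation}
By \eqref{pt1}, the Schwarz inequality, \eqref{asum} and \eqref{Bsum} with
$\theta=\frac23$,
\[
\sum_{j\in\mathcal B_N}|u_j(t,x)|\le C\sqrt N .
\]
If $j\in\mathcal B_{n+1}\setminus\mathcal B_n$, then $j\ge4n/\alpha$ and
\eqref{pt2} applies. H\"older's inequality and \eqref{Bsum}, with
$\theta=\frac45q'=\frac89$ and with $\theta=\frac23$, give
\[
\sum_{j\in\mathcal B_{n+1}\setminus\mathcal B_n}|u_j(t,x)|
\le Cn\beta_n(t)+C\sqrt n\,e^{-2^n/3}.
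\]
The right-hand sides no longer depend on $x$. Adding them for $n\ge N$, we
arrive at
\begin{equation}\label{sup}
\|u(t)\|_{L^\infty}\le C\sqrt N+C\sum_{n\ge N}n\beta_n(t).
\end{equation}

\noindent
{\it Step 3. Integration in time.} We claim that
\begin{equation}\label{beta}
\int_0^1\beta_n(t)^q\,dt\le C2^{-n}.
\end{equation}
Fix $j\ge4n/\alpha$, and cover $[0,1]$ by nonoverlapping intervals
$J\subset[0,2]$ of length $2^{n-\alpha j}\le1$. For $s,t\in J$ write
\[
v_j(t)=e^{-i(t-s)A^{\alpha/2}}v_j(s)+w_j(t,s).
\]
By \eqref{hyp2},
$2^j\|w_j\|_{L^2}\le C2^{n-\alpha j/2}\le C2^{-\alpha j/4}$. With $r=2^{-j}$, the
bound \eqref{ker} and Young's inequality give $\|S_r\|_{2\to q}\le Cr^{2/q-1}$.
Since $w_j$ has spectral support in $[2^{j-1},2^{j+1}]$, it follows that
\[
2^{2j/q}\|w_j\|_{L^q}\le C2^j\|w_j\|_{L^2}\le C2^{-\alpha j/4}.
\]
To the first term we apply Lemma~\ref{lem:disp} with $\rho=2^n$. This gives
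\[
\int_Jb_{j,n}(t)^q\,dt\le C|J|\big(2^{-n}a_j(s)^q+2^{-q\alpha j/4}\big)
\quad\text{for every }s\in J .
\]
We average over $s\in J$ and sum over $J$ and $j$, to find
\[
\int_0^1\beta_n(t)^q\,dt\le C2^{-n}\int_0^2\sum_{j\ge1}a_j(s)^q\,ds
+C\sum_{j\ge4n/\alpha}2^{-q\alpha j/4}.
\]
By \eqref{asum} and $q\ge2$, this proves \eqref{beta}.

It follows that $\sum_{n\ge N}n\beta_n$ has norm at most $CN2^{-N/q}$ in
$L^q(0,1)$. So this sum exceeds $1$ only on a set of measure at most
$CN^q2^{-N}\le C2^{-N/2}$. Now \eqref{tail} follows from \eqref{sup}.
\hfill$\Box$

\medskip\noindent
{\bf Proof of \eqref{lin1} and \eqref{lin2}.} If $cC_1^2<\frac12\log2$, then
\eqref{tail} implies
\[
\int_0^1e^{c\|u(t)\|_{L^\infty}^2}\,dt
\le e^{3cC_1^2}+C\sum_{N\ge3}e^{cC_1^2(N+1)}2^{-N/2}\le C .
\]
We may assume that $I=[0,\tau]$ with $\tau\le1$. For (i), we apply this bound to
$e^{-itA^{\alpha/2}}u_0/\|u_0\|_{H^1}$, for which the left-hand side of
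\eqref{hyp2} vanishes. For (ii), we extend $u$ by $u(t):=e^{-i(t-\tau)A}u(\tau)$
for $t>\tau$. Then $u/M$ satisfies \eqref{hyp1} and \eqref{hyp2} with $\alpha=2$.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:uni}}

Recall Trudinger's inequality in the form $\|w\|_{L^m}\le C\sqrt m\,\|w\|_{H^1}$
for $w\in H^1(\R^2)$ and $2\le m<\infty$ (see \cite{Og}). We have $f(0)=0$, and
hence $|f(z)|\le C_\varepsilon|z|e^{\varepsilon|z|^2}$. Taking $\varepsilon$ small
in terms of $M$ and expanding the exponential, we find $K(M)\ge M$, depending
only on $f$ and $M$, such that
\begin{equation}\label{K}
\|f(w)\|_{L^2}\le K(M)\quad\text{whenever }\|w\|_{H^1}\le M .
\end{equation}
Put $\Gamma(s):=\sup_{|z|\le s}|f'(z)|$. For
$v,w\in H^1_0(\Omega)\cap L^\infty(\Omega)$ we have $f(w)\in H^1_0(\Omega)$ and
\begin{gather}
\|f(w)\|_{H^1}\le\Gamma(\|w\|_{L^\infty})\|w\|_{H^1},\label{n1}\\
\|f(v)-f(w)\|_{L^2}\le
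\big(\Gamma(\|v\|_{L^\infty})+\Gamma(\|w\|_{L^\infty})\big)\|v-w\|_{L^2}.\label{n2}
\end{gather}

Let $X(I,M)$ be the set of maps $u:I\to H^1_0(\Omega)$ such that
\[
\|u(t)\|_{H^1}\le M,\qquad \|u(t)-e^{-i(t-s)A}u(s)\|_{L^2}\le K(M)|t-s|
\quad\text{for all }s,t\in I .
\]
It is a closed subset of $C(I;L^2(\Omega))$. We apply \eqref{lin2} with $K(M)$ in
place of $M$, then \eqref{growth} with $2\varepsilon=cK(M)^{-2}$, and then the
Schwarz inequality. For every $u\in X(I,M)$ and every interval $J\subset I$ with
$|J|\le1$, this yields
\begin{equation}\label{Gamma}
\int_J\Gamma(\|u(t)\|_{L^\infty})\,dt\le C(f,M)\,|J|^{1/2}.
\end{equation}

\noindent
{\bf Proof of \eqref{stab}.} A weak solution $u$ satisfies Duhamel's formula
\[
u(t)=e^{-i(t-s)A}u(s)-i\int_s^te^{-i(t-\tau)A}f(u(\tau))\,d\tau .
\]
If $u$ is bounded by $M$ in $H^1_0(\Omega)$, then \eqref{K} shows that
$u\in X(I,M)$, so that \eqref{Gamma} holds. For two such solutions and $s\le t$,
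\eqref{n2} gives
\[
\|u(t)-v(t)\|_{L^2}\le\|u(s)-v(s)\|_{L^2}
+\int_s^t\gamma(\tau)\|u(\tau)-v(\tau)\|_{L^2}\,d\tau ,
\]
where $\gamma:=\Gamma(\|u\|_{L^\infty})+\Gamma(\|v\|_{L^\infty})$. By
\eqref{Gamma}, $\int_s^t\gamma\,d\tau\le C(1+t-s)$, and Gronwall's lemma proves
\eqref{stab}. The case $t<s$ is symmetric.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:wp}}

\noindent
{\bf Proof of (i).} Let $I=[-T,T]$ with $T\le\frac12$. The set $X(I,2M)$ contains
$0$ and is complete for the metric of $C(I;L^2(\Omega))$. On it we define
\[
\Phi(u)(t):=e^{-itA}u_0-i\int_0^te^{-i(t-\tau)A}f(u(\tau))\,d\tau .
\]
By \eqref{n1} and \eqref{Gamma}, $f(u)\in L^1(I;H^1_0(\Omega))$ with norm at most
$CT^{1/2}$, where $C=C(f,M)$. Hence $\Phi(u)\in C(I;H^1_0(\Omega))$ and
$\|\Phi(u)(t)\|_{H^1}\le M+CT^{1/2}$. The second condition in the definition of
$X(I,2M)$ holds for $\Phi(u)$ by \eqref{K}. By \eqref{n2} and \eqref{Gamma},
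\[
\sup_I\|\Phi(u)-\Phi(v)\|_{L^2}\le CT^{1/2}\sup_I\|u-v\|_{L^2}.
\]
So $\Phi$ is a contraction of $X(I,2M)$ when $T=T(f,M)$ is small. Its fixed point
is a weak solution and belongs to $C(I;H^1_0(\Omega))$.
\hfill$\Box$

\medskip\noindent
{\bf Proof of (ii).} Let $M$ bound $u$ in $H^1_0(\Omega)$. For $\tau\in I$,
Duhamel's formula gives
$\|u(\tau)-u_0\|_{L^2}\le|\tau|(\|Au_0\|_{L^2}+K(M))$. Applying \eqref{stab} to
$u(\cdot+\tau)$ and $u$, we see that $u$ is Lipschitz in time with values in
$L^2(\Omega)$. The equation then shows that $u(t)\in\mathcal D(A)$ and
\begin{equation}\label{H2}
\|Au(t)\|_{L^2}\le e^{C(1+|t|)}\big(\|Au_0\|_{L^2}+K(M)\big)+K(M),
\end{equation}
first for a.e.\ $t$ and then, by weak compactness, for all $t\in I$. Since $S_1$
maps $L^2$ to $L^\infty$, the solution is bounded on $I\times\Omega$. By
\eqref{n2}, $f(u)$ is Lipschitz in time with values in $L^2(\Omega)$. For such a
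forcing term and data in $\mathcal D(A)$, Duhamel's formula defines a function in
$C(I;\mathcal D(A))\cap C^1(I;L^2(\Omega))$ \cite[Section~4.1]{CH}.
\hfill$\Box$

\medskip\noindent
{\bf Proof of (iii).} Since $f(z)\overline z$ is real, pairing the equation with
$u$ shows that $\|u(t)\|_{L^2}$ is constant. The real gradient of $W$ is $f$, so
\eqref{K} gives
\begin{equation}\label{Wlip}
\Big|\int_\Omega\big(W(v)-W(w)\big)\,dx\Big|\le K(M)\|v-w\|_{L^2}
\quad\text{if }\|v\|_{H^1},\ \|w\|_{H^1}\le M .
\end{equation}
If $u_0\in\mathcal D(A)$, then (ii) justifies the computation
\[
\frac d{dt}\mathcal E(u)=\operatorname{Re}(Au+f(u),\partial_tu)_{L^2}
=\operatorname{Re}(i\partial_tu,\partial_tu)_{L^2}=0 .
\]

Now let $u$ be any weak solution on $I$, bounded by $M$, and let $s\in I$. We
approximate $u(s)$ in $H^1_0(\Omega)$ by elements of $\mathcal D(A)$ of norm at
most $M$. The corresponding solutions exist and are bounded by $2M$ for
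$|t-s|\le T(f,M)$, and they converge to $u$ in $L^2(\Omega)$ by \eqref{stab}. By
\eqref{Wlip} and weak lower semicontinuity,
$\mathcal E(u(t))\le\mathcal E(u(s))$ for these $t\in I$. Exchanging $s$ and $t$,
we conclude that the energy is constant.

Finally, let $u_0^k\to u_0$ in $H^1_0(\Omega)$ with $\|u_0^k\|_{H^1}\le M$, and
let $t_k\to t$ in $[-T,T]$. By \eqref{stab}, the solutions satisfy
$u^k(t_k)\to u(t)$ in $L^2(\Omega)$. Conservation of energy and \eqref{Wlip} give
$\|u^k(t_k)\|_{H^1}\to\|u(t)\|_{H^1}$, so the convergence holds in
$H^1_0(\Omega)$. As $u$ is continuous, $u^k\to u$ in $C([-T,T];H^1_0(\Omega))$.
\hfill$\Box$

\medskip\noindent
{\bf Proof of (iv).} If $W\ge0$, then (iii) gives
$\|u(t)\|_{H^1}^2\le\|u_0\|_{L^2}^2+2\mathcal E(u_0)$. Hence (i) can be iterated
with a fixed time step. The bound for $Au$ is \eqref{H2}.
\hfill$\Box$

\appendix
\section{Optimality of the linear estimate}

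We take $\alpha=2$ and give three examples.

\medskip\noindent
{\it The exponent.} We may assume that $B(0,1)\subset\Omega$. Take
$\varphi\in C_0^\infty(B(0,1))$ equal to $1$ on $B(0,\frac12)$, and put
$u_0:=L^{-1/2}\sum_{j=1}^L\varphi(2^j\cdot)$. The gradients of the summands are
supported in disjoint annuli, so $\|u_0\|_{H^1}\le C$. Also
$\|Au_0\|_{L^2}\le C2^L$, and $u_0=\sqrt L$ on $B(0,2^{-L-1})$. For
$0\le t\le4^{-L}$ we have $\|e^{-itA}u_0-u_0\|_{L^2}\le C2^{-L}$, and therefore
$\|e^{-itA}u_0\|_{L^\infty}\ge\sqrt L-C$. Letting $L\to\infty$, we see that the
square in \eqref{lin1} cannot be replaced by a higher power.

\medskip\noindent
{\it The regularity.} Let $\Omega$ be a bounded union of disjoint discs of radii
$2^{-j}$, $j\ge1$. Let $e_j$ be the first eigenfunction of the $j$-th disc, with
maximum $1$. Then $|e^{-itA}e_j|=e_j$, while
$\|(1+A)^{s/2}e_j\|_{L^2}\simeq2^{-(1-s)j}$. So for $s<1$ the group is not even
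bounded from $\mathcal D(A^{s/2})$ to $L^1(0,1;L^\infty(\Omega))$.

\medskip\noindent
{\it The dimension.} For the same construction with balls in $\R^d$, $d\ge3$, we
have $\|e_j\|_{L^m}\simeq2^{-dj/m}$ and $\|e_j\|_{H^1}\simeq2^{(1-d/2)j}$. A bound
from $H^1_0(\Omega)$ to $L^1(0,1;L^m(\Omega))$ then forces $m\le2d/(d-2)$. Thus
the gain over the Sobolev embedding in Theorem~\ref{thm:lin} has no analogue on
arbitrary open sets in higher dimensions.

\end{document}
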